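\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\extd}{\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\begin{document}

\title{Liouville Quantum Gravity from the Fuzzy Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Euclidean quantum gravity in conformal gauge on the fuzzy sphere $M_N(\C)$ has a continuum limit, and that this limit is Liouville quantum gravity. The conformal factor is the matrix exponential $e^{\gamma\Phi}$, and we integrate over all hermitian $\Phi$ with the Liouville action. For every $0<\gamma<2$, the area measure converges to the Liouville measure, the eigenvalues of the Laplacian converge to those of Liouville Brownian motion, and all correlation functions within the Seiberg bounds converge to those of Liouville conformal field theory. In particular, the matrix integrals recover conformal symmetry and the DOZZ formula. The only counterterm in the action is a rescaling of the cosmological constant. The UV/IR anomaly of fuzzy field theory is present in perturbation theory in $\gamma$, but vanishes as $N\to\infty$ at each fixed $\gamma$.
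\end{abstract}
\maketitle

\section{Introduction}

The fuzzy sphere \cite{Mad} replaces functions on $S^2$ by $N\times N$ matrices while keeping the full rotation group. Functional integrals become finite-dimensional, and it was proposed early on \cite{GKP} that one could regularise quantum field theory in this way. The same idea for gravity is one of the main motivations for noncommutative geometry. It can be tested in two dimensions, where the continuum theory is known. This is Liouville quantum gravity \cite{Pol,Dav,DisKaw}, constructed rigorously on the sphere in \cite{DKRV} and with its three-point function determined in \cite{KRV}. The question is whether an integral over fuzzy geometries reproduces it as $N\to\infty$.

Our starting point is the work of Lira-Torres and Majid \cite{LTM}, who solved the quantum Riemannian geometry \cite{BegMa} of the fuzzy sphere with its 3D calculus and used it to define Euclidean quantum gravity. Quantum metrics in that setting are central, which leaves only the six entries of a symmetric $3\times 3$ matrix. Their partition function does not depend on the deformation parameter, so local fluctuations of the geometry cannot emerge from it; see \cite{Ma:IV} for later developments. Other fuzzy gravity actions and their classical limits appear in \cite{AbeNai}. In Connes' approach one integrates over Dirac operators \cite{BarGla}, and Hessam, Khalkhali and Pagliaroli \cite{HKP} found the critical exponents and string equations of minimal models coupled to gravity in certain such ensembles. The surfaces there are the Feynman graphs of the matrix integral. Ferrari, Klevtsov and Zelditch \cite{FKZ} proposed to define 2D gravity as a large $N$ limit of integrals over positive matrices, each viewed as a Bergman metric. We follow their idea that one positive matrix should be one geometry, although with a different dictionary and measure. To our knowledge, convergence of the random geometry itself to Liouville quantum gravity has not been shown in any of these settings.

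There is also a well-known obstacle. Matrices of angular momentum of order $N$ connect distant points of the sphere \cite{Ste}, and they do not decouple in perturbation theory. Chu, Madore and Steinacker \cite{CMS} showed that in $\Phi^4$ theory they leave a finite nonlocal term in the one-loop effective action as $N\to\infty$. Dolan, O'Connor and Pre\v{s}najder \cite{DOP} recovered the commutative perturbation series by modifying the action so as to cancel this `UV/IR anomaly'.

In this paper we keep the calculus and round metric of \cite{LTM}, but allow an arbitrary positive matrix $e^{\gamma\Phi}$ as conformal factor, in the manner of \cite{ConTre}. For the action we take the direct transcription of that of David, Distler and Kawai,
\begin{equation}\label{action}
S_N[\Phi]=\frac1N\Tr\Big(\Phi\Delta\Phi+2Q\Phi+\frac{\mu}{Z_N}e^{\gamma\Phi}\Big),\qquad Q=\frac2\gamma+\frac\gamma2,
\end{equation}
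where $\Delta$ is the fuzzy Laplacian and $Z_N$ is a positive number. We prove that this model converges to Liouville quantum gravity for all $0<\gamma<2$. This covers every matter central charge $25-6Q^2<1$, with pure gravity at $\gamma^2=8/3$. No term is needed to cancel the anomaly. The result cannot be seen perturbatively: we exhibit a response coefficient which is $1-\gamma^2/6+O(\gamma^4)$ for every $N$, yet tends to its commutative value $1$ for every fixed $\gamma$.

Section~\ref{secpre} recalls the fuzzy sphere and the probabilistic tools. Section~\ref{secarea} contains the main work, Theorem~\ref{area}, which says that the matrix exponential of the fuzzy free field converges to Gaussian multiplicative chaos. Section~\ref{secspec} proves convergence of the spectrum, Theorem~\ref{spec}. Section~\ref{secqg} deduces the continuum limit of the interacting theory \eqref{action}, Theorem~\ref{main}.

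Note that multiplicative chaos is known to arise from characteristic polynomials of random matrices, see e.g.\ \cite{BouFal}, where the field being exponentiated is a scalar. Matrix-valued chaos has been constructed in \cite{CRV,Bav} for matrices of fixed size over an ordinary space. In our case the matrix indices are the space, so locality has to be proved.

The reason the anomaly disappears is as follows. The trace of $e^{\gamma\Phi}$ is carried by a fraction $N^{-c}$ of the eigenvectors, whose eigenvalues lie above the rest by an amount of order $\ln N$. The nonlocal modes hardly connect these few states to each other. They do connect them to the remaining states, but this is suppressed by the gap. An expansion around $\gamma=0$ weights all states equally and never sees the gap.

\section{Preliminaries}\label{secpre}

We write $\tau=\frac1N\Tr$ on $M_N(\C)$, with $\|a\|_q=\tau(|a|^q)^{1/q}$ and $\|a\|$ the operator norm. We use H\"older's inequality for these norms, convexity of $\tau e^S$ and $\ln\tau e^S$ in the hermitian matrix $S$, and monotonicity of $\tau F(S)$ in $S$ for increasing $F$. Constants $C,c>0$ are independent of $N$ and may change from line to line, and $N$ is always taken large.

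Let $\xi_k$ be independent standard Gaussians. For $W=\sum\xi_kB_k$ with $B_k$ hermitian, put $\sigma(W)^2=\|\sum B_k^2\|$ and $v(W)^2=\sup\{\sum|\Tr B_kB|^2:\Tr B^*B\le1\}$. Then for $t\ge0$,
\begin{gather}
\PP(\|W\|>t)\le 2Ne^{-t^2/2\sigma^2},\label{tropp}\\
\PP\big(\|W\|>2\sigma+C(\sigma v)^{1/2}(\ln N)^{3/4}+Cvt\big)\le e^{-t^2}.\label{free}
\end{gather}
The first is in \cite{Tro}. The second is due to Bandeira, Boedihardjo and van Handel \cite[Cor.~2.2, Lemma~2.5]{BBH}. We also need the $L^1$ Poincar\'e inequality \cite{Pis} for smooth functions of finitely many $\xi_k$,
\begin{equation}\label{poincare}
\E|F-\E F|\le C\,\E|\nabla F|.
\end{equation}

\subsection{Fuzzy sphere and its conformal metrics}

Let $J_i$ be the angular momentum operators in the $N$-dimensional irreducible representation. Then $x_i=2J_i/N$ obey $[x_i,x_j]=2\imath\lambda_p\eps_{ijk}x_k$ and $\sum x_i^2=1-\lambda_p^2$ with $\lambda_p=1/N$, so $M_N(\C)$ is a quotient of the unit fuzzy sphere of \cite{LTM}. The 3D calculus descends to it, with $\extd a=(\partial_ia)s^i$ and $\partial_i=-\imath[J_i,\ ]$. The round metric $s^i\otimes s^i$ has positive Laplacian $\Delta=-\sum\partial_i^2$.

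By a {\em conformal metric} we mean a positive definite matrix $A$, regarded as the conformal factor. Its integral is $a\mapsto\tau(aA)$. As in two classical dimensions, and as on the noncommutative torus \cite{ConTre}, the Dirichlet form $\tau(a^*\Delta a)$ does not depend on $A$. The Laplacian of $A$ is therefore $A^{-1}\Delta$, which is self-adjoint for the inner product $\tau(a^*Ab)$. We denote its eigenvalues by $0=\lambda_0(A)<\lambda_1(A)\le\cdots$.

On $S^2\subset\R^3$, let $\extd z$ be the uniform probability measure. Closed balls $B(z,r)$ and Lipschitz constants refer to the distance $|z-w|$. For a finite measure $\nu$ we write
\[ \nu(f)=\int f\extd\nu,\qquad \nu^*(r)=\sup_z\nu(B(z,r)).\]
Let $|z\>$ be the coherent state, i.e.\ the unit top eigenvector of $z\cdot J$. The quantisation of a function $f$ and the {\em area measure} of $A$ are
\[ Tf=N\int f(z)|z\>\<z|\,\extd z,\qquad \nu_A(\extd z)=\<z|A|z\>\extd z,\]
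so that $\nu_A(f)=\tau(T(f)A)$. The map $T$ is unital and completely positive, with $\|Tf\|\le\min(\|f\|_\infty,N\|f\|_1)$. The Berezin--Lieb inequalities \cite{Sim} and monotonicity give
\begin{equation}\label{BL}
\int F(\<z|S|z\>)\extd z\le\tau F(S)\le\int F(\psi)\extd z\qquad\text{if } S\le T\psi,
\end{equation}
for $F$ increasing and convex. We also have the standard estimate
\begin{equation}\label{product}
\|T(f)T(v)-T(fv)\|\le CN^{-1/2}\|f\|_\infty\Lip(v).
\end{equation}
Indeed, $Tf=\Pi f\Pi$ for a projection $\Pi$ on $L^2(SU_2)$ whose kernel has modulus $N(1-|z-w|^2/4)^{(N-1)/2}$. Then $T(fv)-T(f)T(v)=\Pi f[v,\Pi]\Pi$, and Schur's test bounds the commutator.

Let $h_k$ be a real orthogonal basis of the nonconstant spherical harmonics. We write $l$ for the spin of $h_k$ and normalise so that $\int h_k^2=1/(2l(l+1))$. A sum of terms indexed by $k$ over a range of $l$ runs over all $k$ with spin in that range. The map $T$ kills spins $l\ge N$, and for $l<N$ one has \cite{Ber}
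\begin{equation}\label{bl}
\<z|Th_k|z\>=b_lh_k(z),\qquad 1\ge b_l=\prod_{i=1}^l\frac{N-i}{N+i}\ge1-\frac{l(l+1)}N.
\end{equation}
Hence $H_k=b_l^{-1/2}Th_k$, for $l<N$, form an orthogonal basis of the traceless hermitian matrices, with $\tau(H_k^2)=\int h_k^2$ and $\Delta H_k=l(l+1)H_k$. Put
\[ a_l=\frac{2l+1}{2l(l+1)},\qquad\sigma_n^2=\sum_{l=1}^na_l=\ln n+O(1).\]
Schur's lemma, and the identity $\sum E_kBE_k=\Tr B$ for a hermitian Hilbert--Schmidt orthonormal basis $E_k$ of $M_N(\C)$, respectively give
\begin{equation}\label{sums}
\sum_{l\le n}H_k^2=\sigma_n^2,\qquad \sum_{l>n}H_kBH_k\le (N/n)^2\,\tau(B)\quad\text{for }B\ge0.
\end{equation}

\subsection{Free field and Liouville measure}

We build the classical and fuzzy free fields from the same Gaussians,
\[ \phi_n=\sum_{l\le n}\xi_kh_k,\qquad X_n=\sum_{l\le n}\xi_kH_k,\qquad X=X_{N-1}.\]
Thus $X$ has density proportional to $e^{-\tau(X\Delta X)}$ on the traceless hermitian matrices. Note that $v(X_{n'}-X_n)\le\sqrt N/n$ for $n<n'$. We write $\E_n$ for expectation conditional on the $\xi_k$ with $l\le n$.

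The covariance of $\phi_n$ is $\sum_{l=1}^na_lP_l(z\cdot w)$, with $P_l$ the Legendre polynomials. It converges in $L^2$ to $G(z,w)=-\ln(|z-w|/2)-\frac12$. The classical bounds
\begin{equation}\label{legendre}
1-P_l(\cos t)\le Cl^2t^2,\qquad |P_l(\cos t)|\le\min\big(1,(l\sin t)^{-1/2}\big)
\end{equation}
show that it equals $-\ln\max(|z-w|,1/n)+O(1)$ for $|z-w|\le1$.

Fix $0<\gamma<2$ and let $M_n=e^{\gamma\phi_n-\gamma^2\sigma_n^2/2}\extd z$. We need the following from the theory of Gaussian multiplicative chaos \cite{Kah,Sha,Bere}, \cite[Chap.~3]{BerPow}. The $M_n$ converge almost surely to a measure $M=M_\infty$ of full support, with $M_n(f)=\E_nM(f)$ for bounded $f$. Moreover, for $0<q<4/\gamma^2$, $n\le\infty$ and $1/n\le r\le2$,
\begin{equation}\label{moments}
\E M_n(B(z,r))^q\le C_q\,r^{\zeta(q)},\qquad\zeta(q)=\gamma Qq-\tfrac12\gamma^2q^2.
\end{equation}
We fix $p\in(1,2]$ with $p<4/\gamma^2$. Then $\zeta(p)-2=(p-1)(2-\gamma^2p/2)>0$, and we fix $\theta\in(0,\frac18]$ with $4\theta p\le\zeta(p)-2$.

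To allow for vertex operators, fix a finite, possibly empty, set of distinct points $z_i$ and real weights $\alpha_i<Q$. Put
\[ u=\sum_i\alpha_iG(z_i,\ ),\qquad M^u=e^{\gamma u}M,\qquad \bar M_n=\prod_i\max(|z-z_i|,1/n)^{-\gamma\alpha_i^+}M_n,\]
where $\alpha^+=\max(\alpha,0)$. For $0\le r\le1$, let $u_r$ be $u$ with each $|z-z_i|$ replaced by $\max(|z-z_i|,r)$.

\begin{lemma}\label{energy}
For a finite measure $\nu$ and integers $l\ge1$, $n'>n\ge1$,
\begin{gather*}
\sup_z\int|P_l(z\cdot w)|\,\nu(\extd w)\le2\nu^*(l^{-1/2})+Cl^{-1/4}\nu(1),\\
\Big(\sum_{n<l\le n'}\nu(h_k)^2\Big)^{1/2}\le C(\ln n')^{1/2}\big(n^\theta\nu^*(n^{-1/2})+n^{-\theta}\nu(1)\big).
\end{gather*}
\end{lemma}
\begin{proof}
For the first, use \eqref{legendre} inside and outside the balls $B(\pm z,l^{-1/2})$. The sum in the second is $\sum_{l=n+1}^{n'}a_l\iint P_l\,\extd\nu\,\extd\nu$. By the first, this is at most $C(\ln n')\nu(1)(\nu^*(n^{-1/2})+n^{-1/4}\nu(1))$, and we apply the arithmetic-geometric mean inequality.
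\end{proof}

\begin{lemma}\label{classical}
There is $q\in(0,1)$ such that, for $n\le\infty$ and $1/n\le r\le2$,
\begin{enumerate}
\item $\|M_n^*(r)\|_{L^p}\le Cr^{4\theta}$;
\item $\E\bar M_n(B(z_i,r))^q\le Cr^c$ and $\E\bar M_n(1)^q\le C$;
\item $\E|M(f)-M_n(f)|\le C\|f\|_\infty(\ln2n)^{1/2}n^{-\theta}$ for $n<\infty$ and bounded $f\ge0$.
\end{enumerate}
There are also $\beta>0$ and an almost surely finite $D\ge1$ with $(M^u)^*(r)\le Dr^\beta$ for all $r>0$.
\end{lemma}
\begin{proof}
For (1), apply \eqref{moments} to balls of radius $2r$ centred on an $r$-net of $Cr^{-2}$ points. For (2), choose $q$ so small that $\zeta(q)>\gamma\alpha_i^+q$ for all $i$, which is possible as $\alpha_i<Q$. Then decompose into dyadic annuli around $z_i$ down to radius $1/n$, and use \eqref{moments} and subadditivity of $t^q$.

For (3), apply \eqref{poincare} to $M_{2n}(f)$ in the variables with $n<l\le2n$. The partial derivatives are $\gamma M_{2n}(fh_k)$, so Lemma~\ref{energy} and (1) give the stated bound for $M_{2n}(f)-M_n(f)$. Now sum over $n,2n,4n,\dots$.

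Finally, $(M^u)^*(r)\le C\sum_i\bar M_\infty(B(z_i,t))+Ct^{-\gamma Q}M^*(r)$ for $0<t\le1$. Taking $t^{\gamma Q}=r^\theta$ gives $\E(M^u)^*(r)^q\le Cr^c$. The last claim follows by Borel--Cantelli along dyadic $r$.
\end{proof}

\section{Continuum limit of the area measure}\label{secarea}

The conformal metric studied in this section and the next is
\begin{equation}\label{AN}
\CA_N=Z_N^{-1}e^{\gamma(X+Tu)},\qquad Z_N=\E\,\tau e^{\gamma X}.
\end{equation}
This also defines the constant in \eqref{action}. The proof that $\nu_{\CA_N}\to M^u$ uses three scales $K\ll\Lambda\ll L$, namely
\[ K=\lceil e^{(\ln N)^{2/3}}\rceil,\qquad\Lambda=\lceil\sqrt N(\ln N)^{-2}\rceil,\qquad L=\lceil Ne^{-(\ln N)^{3/4}}\rceil.\]
We first compare $X$ with the classical field $\phi_\Lambda$, at the cost of a factor $K^{o(1)}$. We then show that the modes below $L$ are local on the length scale $1/K$. This allows an averaging argument which gains a power of $K$ and so outweighs the loss. The modes above $L$ are restored at the end.

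A random variable is {\em mild} if all its $L^q$ norms, $q<\infty$, are at most $K^{o(1)}$. It is {\em negligible} if they are all $O(K^{-a})$ for every $a$. An event is {\em likely} if it has probability $1-O(K^{-c})$. Note that powers of $\ln N$ are mild, while positive powers of $L/N$ are negligible. A function $f$ is {\em admissible} if $-\ln K\le f\le0$ and $\Lip(f)\le K$. All estimates are uniform in admissible $f$ and in the parameters $n,n',r$ over the stated ranges. For $L\le n<N$ and real $g$, put
\[ A_n(g)=e^{\gamma(X_n+Tg)}/Z',\qquad Z'=\E\,\tau e^{\gamma X_L}.\]

\subsection{Comparison with the classical field}

\begin{lemma}\label{compare}
For $L\le n<N$ there is a mild $\Theta$ such that
\[ \ln A_n(g)\le T(\ln\rho)+\ln\Theta\]
in each of the following cases:
\begin{enumerate}
\item[(a)] $g$ is bounded and $\rho$ is the density of $e^{\gamma\sup g}M_\Lambda$;
\item[(b)] $g=u_r+f$ with $0\le r\le1$ and $f\le0$, and $\rho$ is the density of $\bar M_\Lambda$.
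\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Lambda'=\lceil\sqrt N(\ln N)^2\rceil$ and write $R=X_n-T\phi_\Lambda=R_1+R_2$, where
\[ R_1=\sum_{l\le\Lambda}(1-b_l^{1/2})\xi_kH_k+X_{\Lambda'}-X_\Lambda,\qquad R_2=X_n-X_{\Lambda'}.\]
By \eqref{bl}, $\sum_{l=1}^\Lambda a_l(1-b_l)\le1$, so $\sigma(R_1)^2\le C\ln\ln N$. Also $\sigma(R_2)^2\le\ln N$ and $v(R_2)\le(\ln N)^{-2}$. Applying \eqref{tropp} to $R_1$ and \eqref{free} to $R_2$ gives
\[ \E e^{q\|R\|}\le\exp\big(C_q(\ln N\ln\ln N)^{1/2}\big),\]
so $e^{\gamma\|R\|}$ is mild. Next, the lower bound in \eqref{BL} gives
\[ \ln Z'\ge\tfrac12\gamma^2\sum_{l=1}^La_lb_l\ge\tfrac12\gamma^2(\sigma_\Lambda^2-1).\]
This proves (a). For (b), we have $g\le C-\sum\alpha_i^+\ln|z-z_i|$ and
\[ -\ln|z-z_i|\le-\ln\max(|z-z_i|,1/\Lambda)+\ln\frac{\sqrt N}\Lambda+\ln^+\frac1{\sqrt N|z-z_i|}.\]
The middle term is $O(\ln\ln N)$. The last has $L^1$ norm $O(1/N)$, so its quantisation is bounded. Both can be absorbed in $\ln\Theta$.
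\end{proof}

\subsection{Locality}

We measure the nonlocality of a hermitian matrix $S$ by
\[ \eta(S)=N^{-1/2}+\sup\{\|[S,Tv]\|: v\text{ real},\ \Lip(v)\le1\}.\]

\begin{lemma}\label{local}
For $n'<n$ and $L\le n<N$, we have $\|\eta(X_n-X_{n'})\|_{L^q}\le C_q(n/N)^{1/5}\ln N$, where $X_0=0$. For $0\le r\le1$ and admissible $f$, we have $\eta(T(u_r+f))\le CN^{-1/2}\ln N$.
\end{lemma}
\begin{proof}
Let $S=X_n-X_{n'}$ and $\kappa=\sum_i\|[x_i,S]\|+N^{-1/2}\|S\|$. The matrix $\sum_i\sum_{l\le n}(\imath[x_i,H_k])^2$ is rotationally invariant, hence equal to its normalised trace
\[ \frac4{N^2}\sum_{l\le n}\tau(H_k\Delta H_k)\le\frac{2(n+1)^2}{N^2}.\]
So \eqref{tropp} gives $\|\kappa\|_{L^q}\le C_q(n/N)\ln N$, and also bounds the $L^q$ norm of $\|S\|$ by $C_q\ln N$.

Consider first $v(z)=y\cdot z$ with $y\in\R^3$, for which $Tv=\frac N{N+1}\,y\cdot x$. Differentiating $T(e^{\imath(1-t)v})e^{\imath tTv}$ in $t$ and using \eqref{product} gives $\|T(e^{\imath v})-e^{\imath Tv}\|\le C|y|N^{-1/2}$. Since $\|[S,e^{\imath Tv}]\|\le\|[S,Tv]\|$, it follows that
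\[ \|[S,T(e^{\imath y\cdot z})]\|\le C|y|\kappa.\]
Now let $\Lip(v)\le1$. After subtracting a constant, extend $v$ to a $C$-Lipschitz function on $\R^3$ supported in the ball of radius $2$, and convolve it with a Gaussian of width $\eps$. This changes $v$ by at most $C\eps$, and the result has Fourier transform bounded by $Ce^{-\eps^2|y|^2/2}$. Hence $\|[S,Tv]\|\le C\eps\|S\|+C\eps^{-4}\kappa$, and we take $\eps=(n/N)^{1/5}$.

For $r\ge1/N$, the second claim follows from \eqref{product} and its adjoint, since $\|u_r+f\|_\infty\le C\ln N$. For $r<1/N$ we use in addition
\begin{equation}\label{ureg}
\|Tu_r-Tu_{1/N}\|\le N\|u_r-u_{1/N}\|_1\le C/N.\qedhere
\end{equation}
\end{proof}

The next lemma takes a slowly varying function out of a matrix exponential. The error is relative to $\tau e^S$ and does not involve $\|S\|$.

\begin{lemma}\label{factor}
For $S$ hermitian and $v$ real and Lipschitz,
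\[ \big|\tau e^{S+Tv}-\tau(T(e^v)e^S)\big|\le Ce^{\sup v}\Lip(v)\,\eta(S)\,\tau e^S.\]
\end{lemma}
\begin{proof}
Put $V=Tv$, $S_t=S+tV$ and $f_t=e^{(1-t)v}$. Then
\[ \frac{\extd}{\extd t}\tau(T(f_t)e^{S_t})=\int_0^1\tau\big(T(f_t)e^{sS_t}Ve^{(1-s)S_t}\big)\extd s-\tau(T(f_tv)e^{S_t}).\]
The $s$-derivative of $e^{sS_t}Ve^{(1-s)S_t}$ is $e^{sS_t}[S,V]e^{(1-s)S_t}$. By H\"older's inequality, its $\|\ \|_1$ norm is at most $\|[S,V]\|\tau e^{S_t}$. The displayed derivative is therefore bounded in modulus by
\[ \big(\|f_t\|_\infty\|[S,V]\|+\|T(f_t)V-T(f_tv)\|\big)\tau e^{S_t}.\]
Now use \eqref{product} and $\|f_t\|_\infty\tau e^{S_t}\le e^{\sup v}\tau e^S$, and integrate over $0\le t\le1$.
\end{proof}

\begin{lemma}\label{mass}
Let $g=u_r+f$ with $0\le r\le1$ and $f$ admissible. Let $\rho,\Theta$ be as in either case of Lemma~\ref{compare} with $n=L$, taking $r>0$ in case (a). There is a negligible $\eps$ such that, for all $z$ and all $t\ge1/K$,
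\[ \nu_{A_L(g)}(B(z,t))\le\Theta\Big(\int_{B(z,2t)}\rho+\eps\int\rho\Big).\]
\end{lemma}
\begin{proof}
Let $S=\ln A_L(g)$, so that $\eta(S)$ is negligible by Lemma~\ref{local}. Let $v(w)=-K^2(|w-z|-t)^+$, which vanishes on $B(z,t)$ and is at most $-K$ outside $B(z,2t)$. By Lemma~\ref{factor} and \eqref{BL}, the left hand side is at most
\[ \tau e^{S+Tv}+CK^2\eta(S)\tau e^S\le\Theta\int\big(e^v+CK^2\eta(S)\big)\rho.\]
We take $\eps=e^{-K}+CK^2\eta(S)$.
\end{proof}

\subsection{The local modes}

We identify the limit by conditioning on the low modes, as is done for scalar fields in \cite{Sha,Bere}.

\begin{proposition}\label{low}
For admissible $f$, it is likely that
\[ |\tau A_L(u+f)-M^u(e^{\gamma f})|\le K^{-c}.\]
\end{proposition}
\begin{proof}
Let $r=K^{-\theta/(2\gamma Q)}$ and $g=u_r+f$. Then $\|g\|_\infty\le C\ln K$, $\Lip(g)\le CK$ and
\[ b:=e^{\gamma\sup g}\le CK^{\theta/2}.\]
Put $A=A_L(g)$. We compute $\E_K\tau A$, bound the fluctuations around it, and then remove the cutoff $r$.

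(1) We have $X_K=T\tilde\phi$ for $\tilde\phi=\sum_{l\le K}b_l^{-1/2}\xi_kh_k$. By Bernstein's inequality, a spherical polynomial of degree $K$ has Lipschitz constant at most $CK$ times its sup norm. Its sup norm is therefore at most twice its maximum modulus on a fixed net of $CK^2$ points. The pointwise variances of $\phi_K$ and $\tilde\phi$ are $O(\ln K)$, and that of their difference is negligible by \eqref{bl}. A union bound shows that each $L^q$ norm of $e^{\|\phi_K\|_\infty}$, $e^{\|\tilde\phi\|_\infty}$ and $\Lip(\tilde\phi)$ is at most a power of $K$, and that $\|e^{\gamma\tilde\phi}-e^{\gamma\phi_K}\|_\infty$ is negligible.

Let $Y=X_L-X_K$. Then $\eta(\gamma Y)$ is negligible, and $\tau e^{\gamma Y}/Z'\le e^{\gamma\|\tilde\phi\|_\infty}\Theta M_\Lambda(1)$ by Lemma~\ref{compare}(a). Lemma~\ref{factor} with $S=\gamma Y$ and $v=\gamma(\tilde\phi+g)$ now gives
\[ \tau A=\tau\big(T(e^{\gamma(\phi_K+g)})e^{\gamma Y}\big)/Z'+\eps M_\Lambda(1)\]
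with $\eps$ negligible. As $M_\Lambda(1)$ is bounded in $L^p$, the last term is $O(K^{-a})$ in $L^1$ for every $a$. The matrix $Y$ is independent of $\phi_K$ and its law is rotationally invariant, so $\E e^{\gamma Y}$ is a multiple of the identity. Hence
\[ \E_K\tau A=\omega M_K(e^{\gamma g})+O(K^{-a})\quad\text{in }L^1,\]
for a number $\omega$ independent of $g$. The same argument applies to $g=0$, where taking expectations gives $\omega=1+O(K^{-a})$. By Lemma~\ref{classical}(3),
\begin{equation}\label{mean}
\E|\E_K\tau A-M(e^{\gamma g})|\le K^{-\theta/2+o(1)}.
\end{equation}

(2) We apply \eqref{poincare} in the variables with $K<l\le L$, using $\partial\tau A/\partial\xi_k=\gamma\tau(H_kA)$. For $l\le\Lambda$ we have $\tau(H_kA)=b_l^{-1/2}\nu_A(h_k)$ with $b_l\ge\frac12$. Lemma~\ref{mass} in case (a), Lemma~\ref{classical}(1) and H\"older's inequality give $\E\nu_A^*(K^{-1/2})\le bK^{-2\theta+o(1)}$ and $\E\nu_A(1)\le bK^{o(1)}$. So by Lemma~\ref{energy},
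\[ \E\Big(\sum_{K<l\le\Lambda}\tau(H_kA)^2\Big)^{1/2}\le bK^{-\theta+o(1)}.\]
For the other modes, Bessel's inequality gives
\[ \Big(\sum_{l>\Lambda}\tau(H_kA)^2\Big)^{1/2}\le\Lambda^{-1}\|A\|_2\le\Lambda^{-1}N^{\frac1p-\frac12}\|A\|_p.\]
If $\rho_\Lambda$ is the density of $M_\Lambda$, then $\|A\|_p\le b\Theta\|\rho_\Lambda\|_p$ by \eqref{BL}, and
\begin{equation}\label{rhop}
\E\int\rho_\Lambda^p=e^{\gamma^2p(p-1)\sigma_\Lambda^2/2}\le CN^{\gamma^2p(p-1)/4}.
\end{equation}
These modes therefore contribute at most $N^{-(p-1)(1/p-\gamma^2/4)+o(1)}$ in expectation, which is negligible as $p<4/\gamma^2$. Combining with \eqref{mean},
\[ \E|\tau A-M(e^{\gamma g})|\le K^{-\theta/2+o(1)}.\]

(3) Put $A'=A_L(u_{1/N}+f)$. The function $u_{1/N}-u_r$ is bounded by $C\ln N$ and supported in the balls $B(z_i,r)$. Convexity of $\tau\exp$ along the segment from $\ln A$ to $\ln A'$ gives
\[ |\tau A'-\tau A|\le C\ln N\sum_i(\nu_A+\nu_{A'})(B(z_i,r)).\]
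By Lemma~\ref{mass} in case (b), Lemma~\ref{classical}(2) and Markov's inequality, it is likely that this is at most $K^{-c}$. The same holds for
\[ |M(e^{\gamma g})-M^u(e^{\gamma f})|\le C\sum_i\bar M_\infty(B(z_i,r)).\]
Finally, $\tau A_L(u+f)=e^{O(1/N)}\tau A'$ by \eqref{ureg}, and it is likely that $\tau A'\le\Theta\bar M_\Lambda(1)\le K$.
\end{proof}

\subsection{The nonlocal modes}

The remaining matrix $X-X_L$ is not small, having norm of order $(\ln N)^{3/8}$. We control it by a trace norm version of second order perturbation theory across a gap.

\begin{lemma}\label{gap}
Let $S,W$ be hermitian and $P$ an orthogonal projection commuting with $S$. Suppose that $\tau e^S\le m$, $\tau e^{S+W}\le m$ and $\tau((1-P)e^S)\le e^{-h}m$ with $h>0$. Then
\[ \|e^{(S+W)/2}-e^{S/2}\|_2\le\sqrt m\,\Big(\|PWP\|+\frac{2\|W\|+\|W\|^2}h\Big).\]
\end{lemma}
\begin{proof}
Adding a constant to $S$, we may take $m=1$. Put $P'=1-P$ and $w=\|W\|$. For $0<t\le\frac12$, both $e^{tS}$ and $e^{t(S+W)}$ have $\|\ \|_{1/t}$ norm at most $1$, and $\|P'e^{tS}\|_{1/t}\le e^{-ht}$. Multiply Duhamel's formula
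\[ e^{t(S+W)}-e^{tS}=\int_0^te^{(t-s)(S+W)}We^{sS}\extd s\]
on the right by $P'$. H\"older's inequality gives $\|e^{t(S+W)}P'\|_{1/t}\le e^{-ht}+w/h$. Now take $t=\frac12$ in the same formula and substitute $W=PWP+WP'+P'WP$. The three terms have $\|\ \|_2$ norms at most $\frac12\|PWP\|$, $w/h$ and $w/h+w^2/2h$ respectively.
\end{proof}

\begin{proposition}\label{high}
Let $L\le n<n'<N$ and $g=u+f$ with $f$ admissible. It is likely that
\[ \|A_{n'}(g)^{1/2}-A_n(g)^{1/2}\|_2\le C\,\frac{1+\ln(N/n)}{\ln N}\,\big(N^{-c}+\tau A_n(g)\big)^{1/2}.\]
\end{proposition}
\begin{proof}
Let $S=\ln A_n(g)$ and $W=\gamma(X_{n'}-X_n)$, which are independent. Let $P$ be the spectral projection of $S$ for $[0,\infty)$. Both $\tau P$ and $\tau((1-P)e^S)$ are at most $\tau e^{S/2}$. By Lemma~\ref{compare}(b), $\tau e^{S/2}\le\Theta^{1/2}\int\rho^{1/2}$. Since $\gamma\alpha_i^+/2<\gamma Q/2<2$,
\[ \E\int\rho^{1/2}\le e^{-\gamma^2\sigma_\Lambda^2/8}\int\prod_i|z-z_i|^{-\gamma\alpha_i^+/2}\extd z=N^{-\gamma^2/16+o(1)}.\]
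So with $c=\gamma^2/40$, it is likely that $\tau e^{S/2}\le N^{-2c}$.

Condition on such an $S$. By \eqref{sums}, $\sigma(PWP)^2\le\gamma^2(N/L)^2\tau P\le N^{-2c+o(1)}$. Hence $\|PWP\|\le N^{-c/2}$ is likely, by \eqref{tropp}. Also $\sigma(W)^2\le C(1+\ln(N/n))$ and $v(W)\le N^{-1/2+o(1)}$. Hence $\|W\|^2\le C(1+\ln(N/n))$ is likely, by \eqref{free} with $t=\ln N$.

Apply Lemma~\ref{gap} with $m=\max(N^{-c},\tau e^S,\tau e^{S+W})$ and $h=c\ln N$. It shows that the norm $d$ to be estimated obeys
\[ d\le\delta\sqrt m,\qquad\delta=C\,\frac{1+\ln(N/n)}{\ln N}\le C(\ln N)^{-1/4}.\]
The triangle inequality gives $\sqrt m\le(N^{-c}+\tau e^S)^{1/2}+d$, and the result follows as $\delta\le\frac12$.
\end{proof}

\begin{theorem}\label{area}
Let $0<\gamma<2$ and $\alpha_i<Q$. For every continuous $f$ on $S^2$,
\[ \nu_{\CA_N}(f)=\frac{\tau\big(T(f)e^{\gamma(X+Tu)}\big)}{\E\,\tau e^{\gamma X}}\ \longrightarrow\ \int fe^{\gamma u}\extd M\]
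in probability as $N\to\infty$. When $u=0$, the convergence holds in $L^q$ for all $1\le q<4/\gamma^2$.
\end{theorem}
\begin{proof}
Propositions~\ref{low} and~\ref{high}, with $n=L$ and $n'=N-1$, give
\begin{equation}\label{traces}
\tau A_{N-1}(u+f)\to M^u(e^{\gamma f})
\end{equation}
in probability for each fixed Lipschitz $f\le0$. Adding constants removes the sign condition. The logarithms of both sides are $\gamma$-Lipschitz in $f$ for the sup norm, so \eqref{traces} extends to all real continuous $f$.

Next let $F=\tau A_{N-1}(0)$ and $1\le q<q'<4/\gamma^2$. By the same two propositions, $F\le C(1+M(1))$ on a likely event. Also $F\le\Theta M_\Lambda(1)$, so $\|F\|_{L^{q'}}\le K^{o(1)}$, and the complementary event contributes $o(1)$ to $\E F^q$. Thus $F^q$ is uniformly integrable. In particular $Z_N/Z'=\E F\to\E M(1)=1$.

Finally, by \eqref{traces}, the convex functions $t\mapsto\tau A_{N-1}(u+tf)$ converge pointwise in probability to the differentiable function $M^u(e^{\gamma tf})$. Their derivatives at $0$ lie between difference quotients and so also converge. This is the first claim. The second follows from it and $|\nu_{\CA_N}(f)|\le\|f\|_\infty FZ'/Z_N$.
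\end{proof}

We can now see that the limit does not commute with expansion in $\gamma$. Take $u=0$ and a mode $k$ of spin $1$, and consider the response of the area to this mode,
\[ \chi_N(\gamma)=\frac{\E\,\xi_k\tau(H_k\CA_N)}{\gamma\,\tau(H_k^2)}=\frac{\E\int_0^1\tau(H_ke^{t\gamma X}H_ke^{(1-t)\gamma X})\extd t}{Z_N\,\tau(H_k^2)},\]
where we integrated by parts. Here $H_k$ is proportional to a component of $J$. Expanding at fixed $N$ and using rotational invariance,
\[ \chi_N(\gamma)=1-\frac{\gamma^2}{12}\,\frac{\E\,\tau(X\Delta X)}{\tau(\sum_iJ_i^2)}+O(\gamma^4)=1-\frac{\gamma^2}6+O(\gamma^4),\]
since the numerator is $(N^2-1)/2$ and the denominator is $(N^2-1)/4$. The term $-\gamma^2/6$ is an instance of the anomaly of \cite{CMS}, and is the same for every $N$. On the other hand $\E\,\xi_kM(h_k)=\gamma\int h_k^2$, so Theorem~\ref{area} gives $\chi_N(\gamma)\to1$ for each $0<\gamma<2$.

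\section{Spectrum of the Laplacian}\label{secspec}

For a finite measure $\nu$ of full support, let
\[ \lambda_j(\nu)=\inf_{V}\ \sup_{0\ne f\in V}\frac{\int|\nabla f|^2\extd z}{\nu(|f|^2)},\]
where $V$ runs over the $(j+1)$-dimensional subspaces of $C^\infty(S^2)$. For the Liouville measure these are, up to a fixed normalisation, the eigenvalues of the generator of Liouville Brownian motion \cite{GRV,BerWon}.

Weak convergence of area measures does not imply convergence of eigenvalues, because a tiny ball of area $1/\ln N$ could support an extra eigenfunction of bounded energy. We first exclude this. Since $Z_N/Z'\to1$, we may work throughout with $A=A_{N-1}(u)$. Let $D,\beta$ be as in Lemma~\ref{classical}.

\begin{lemma}\label{regular}
With probability tending to $1$, we have $\|A\|\le NK^{-c}$ and
\[ \nu_A^*(r)\le CD\big(r^\beta+(\ln N)^{-3/2}\big)\qquad\text{for all }r>0.\]
\end{lemma}
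\begin{proof}
Let $a=N/K$ and apply \eqref{BL} to $F(t)=(e^t-a)^+$, using Lemma~\ref{compare}(b). This gives
\[ \frac{\|A\|-a}N\le\int(\Theta\rho-a)^+\le\Theta\sum_i\bar M_\Lambda(B(z_i,1/K))+a^{1-p}\Theta^pK^C\int\rho_\Lambda^p.\]
The first claim follows from Lemma~\ref{classical}(2) and \eqref{rhop}, as $\gamma^2p/4<1$.

For the second, let $r_0=(\ln N)^{-2/\beta}$. By monotonicity and covering, it suffices to treat balls $B=B(z,r)$ with $r\in[r_0,1]$ dyadic and $z$ in an $r$-net. There are $(\ln N)^{O(1)}$ such balls, so we can intersect likely events over all of them. For each one, take the admissible function
\[ f(w)=-\frac2\gamma(\ln\ln N)\min\Big(1,\frac{(|w-z|-r)^+}r\Big).\]
Then $e^{\gamma f}$ equals $1$ on $B$ and $(\ln N)^{-2}\le r^\beta$ outside $B(z,2r)$, so $M^u(e^{\gamma f})\le CDr^\beta$.

Let $n=\lceil N(\ln N)^{-C_0}\rceil$. By Lemma~\ref{local}, we can choose the constant $C_0$ so large that, with probability tending to $1$, we have $\Lip(f)\,\eta(\ln A_n(u))\le(\ln N)^{-2}$ for all these $f$. Proposition~\ref{low}, and Proposition~\ref{high} from $L$ to $n$, show that the bounds $\tau A_n(u+f)\le CDr^\beta$ and $\tau A_n(u)\le CD$ are likely. Lemma~\ref{factor} with $v=\gamma f$ then gives $\nu_{A_n(u)}(B)\le CDr^\beta$. Finally, $\nu_A(B)=\|T(1_B)^{1/2}A^{1/2}\|_2^2$, so Proposition~\ref{high} from $n$ to $N-1$ gives
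\[ \nu_A(B)\le2\nu_{A_n(u)}(B)+2\|A^{1/2}-A_n(u)^{1/2}\|_2^2\le CDr^\beta+CD\Big(\frac{\ln\ln N}{\ln N}\Big)^2.\qedhere\]
\end{proof}

\begin{theorem}\label{spec}
Let $0<\gamma<2$ and $\alpha_i<Q$. Then $\lambda_j(\CA_N)\to\lambda_j(M^u)$ in probability for every $j$.
\end{theorem}
\begin{proof}
The $\sqrt2H_k$ are orthonormal for the Dirichlet form on matrices modulo scalars. By the min-max principle, the $1/\lambda_j(A)$ for $j\ge1$ are the nonzero eigenvalues of the positive operator on $\ell^2$ with entries
\[ (B_N)_{kk'}=2\tau(H_kAH_{k'})-2\tau(AH_k)\tau(AH_{k'})/\tau A,\]
extended by zero to spins $\ge N$. Likewise, the $1/\lambda_j(M^u)$ are the max-min values of
\[ B_{kk'}=2M^u(h_kh_{k'})-2M^u(h_k)M^u(h_{k'})/M^u(1).\]
Each entry of $B_N$ converges in probability to that of $B$, by Theorem~\ref{area}, \eqref{product} and \eqref{bl}. It remains to bound the tails.

Fix $n$ and let $y=\sum_{l>n}y_kH_k$ with $\sum|y_k|^2\le1$. Split $y=y'+y''$ according to $l\le\Lambda$ or $l>\Lambda$. On the event of Lemma~\ref{regular},
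\[ \tau(y''^*Ay'')\le\Lambda^{-2}\|A\|\le(\ln N)^4K^{-c}.\]
Next, $y'=Tg$ for $g=\sum_{n<l\le\Lambda}b_l^{-1/2}y_kh_k$. The Kadison--Schwarz inequality gives $y'y'^*\le T(|g|^2)$, so $\tau(y'^*Ay')\le\nu_A(|g|^2)$. As $b_l\ge\frac12$, this is at most twice the norm on $L^2(\nu_A)$ of the integral operator with kernel $\sum_{n<l\le\Lambda}h_k(z)h_k(w)$. Schur's test and Lemmas~\ref{energy} and~\ref{regular} bound that norm by
\[ \sum_{l=n+1}^\Lambda a_l\big(2\nu_A^*(l^{-1/2})+Cl^{-1/4}\nu_A(1)\big)\le CD\big(n^{-c}+(\ln N)^{-1/2}\big).\]
So the compression of $B_N$ to spins $l>n$ has norm at most $CD(n^{-c}+o(1))$. The same Schur test bounds the compression of $B$ by $CDn^{-c}$. An off-diagonal block of a positive operator has norm at most the geometric mean of the norms of the diagonal blocks. Hence $B$ is compact and, letting $N\to\infty$ and then $n\to\infty$, we have $\|B_N-B\|\to0$ in probability. The eigenvalues therefore converge.
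\end{proof}

\section{Liouville quantum gravity on the fuzzy sphere}\label{secqg}

We now integrate over all conformal metrics with the action \eqref{action}, where $\mu>0$. Its three terms are the fuzzy versions of those in $\frac1{4\pi}\int(|\nabla\phi|^2+QR\phi+\mu e^{\gamma\phi})\,\extd\mathrm{vol}$ on the unit sphere, where $R=2$. As in the continuum, the integral over the constant mode converges only in the presence of vertex operators. We define
\[ V_\alpha(z)=\exp\Big(\alpha\<z|\Phi|z\>-\tfrac12\alpha^2\,\E\<z|X|z\>^2\Big),\qquad \CC_N=\int\prod_iV_{\alpha_i}(z_i)\,e^{-S_N[\Phi]}\,\extd\Phi.\]
Here $\Phi=t+X$ with $t\in\R$ and $X$ traceless hermitian, and $\extd\Phi=\extd t\,\extd X$ is Lebesgue measure, normalised by $\int e^{-\tau(X\Delta X)}\extd X=1$. We assume the Seiberg bounds
\[ \alpha_i<Q,\qquad s:=\frac1\gamma\Big(\sum_i\alpha_i-2Q\Big)>0,\]
which are the conditions for the continuum functional integral to be finite and nonzero \cite{DKRV}. Let $\PP_N$ be the probability measure on hermitian matrices given by the integrand of $\CC_N$ divided by $\CC_N$.

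The corresponding continuum objects of David, Kupiainen, Rhodes and Vargas \cite[Sec.~3]{DKRV} are as follows. The correlation function is
\begin{equation}\label{dkrv}
\CC=\frac{\Gamma(s)}{\gamma\mu^s}\,\prod_{i<j}e^{\alpha_i\alpha_jG(z_i,z_j)}\ \E\,M^u(1)^{-s}.
\end{equation}
This is their formula written on $S^2$ rather than in a stereographic chart, up to the conventional constant rescalings of $\mu$ and of each $V_\alpha$. The Liouville measure is $\mathcal M=\mathfrak a\,M^u/M^u(1)$. Here the law of $M^u$ is reweighted by $M^u(1)^{-s}$, and the total area $\mathfrak a$ is an independent Gamma variable of shape $s$ and rate $\mu$.

\begin{theorem}\label{main}
Let $0<\gamma<2$ and $\mu>0$, and assume the Seiberg bounds. Then $\CC_N\to\CC$ as $N\to\infty$. Moreover, under $\PP_N$, the area measure and the Laplace eigenvalues of the conformal metric $e^{\gamma\Phi}/Z_N$ converge jointly in law to $\mathcal M$ and $(\lambda_j(\mathcal M))_{j\ge0}$, for the weak and product topologies.
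\end{theorem}
\begin{proof}
The vertex operators are exponentials of linear functions of $\xi$. Completing the square shifts $\xi_k$ by $\sum_i\alpha_ib_l^{1/2}h_k(z_i)$, and hence shifts $X$ by
\[ \sum_i\alpha_i\sum_kh_k(z_i)Th_k=Tu.\]
It also produces the factor $\prod_{i<j}e^{\alpha_i\alpha_jG_N(z_i,z_j)}$, where
\[ G_N(z,w)=\E\<z|X|z\>\<w|X|w\>=\int G(z,y)\,N\big(1-|y-w|^2/4\big)^{N-1}\extd y.\]
The kernel is an approximate identity, so $G_N(z,w)\to G(z,w)$ for $z\ne w$. After the shift, the conformal metric is $e^{\gamma t}\CA_N$. We replace $t$ by the total area $\mathfrak a=e^{\gamma t}\tau\CA_N$, so that
\begin{equation}\label{zeromode}
e^{\gamma st-\mu e^{\gamma t}\tau\CA_N}\extd t=\gamma^{-1}(\tau\CA_N)^{-s}\,\mathfrak a^{s-1}e^{-\mu\mathfrak a}\extd\mathfrak a.
\end{equation}
Thus $\CC_N$ is given by \eqref{dkrv} with $G_N$ and $\tau\CA_N$ in place of $G$ and $M^u(1)$.

For the negative moments we use the argument of Paouris and Valettas \cite{PaoVal}. The function $F_N=\ln\tau\CA_N$ is convex in $\xi$. Ehrhard's inequality \cite{Ehr} therefore says that $\Psi_N(t)=\mathcal N^{-1}(\PP(F_N\le t))$ is concave, where $\mathcal N$ is the standard normal distribution function. By Theorem~\ref{area}, $F_N$ converges in probability to the finite random variable $\ln M^u(1)$. So there are $a<b$ with $\Psi_N(a)\le-1$ and $\Psi_N(b)\ge1$ for all large $N$. Concavity then gives
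\[ \PP(F_N\le t)\le\mathcal N\Big(-\frac{2(a-t)}{b-a}\Big),\qquad t\le a.\]
Every negative moment of $\tau\CA_N$ is therefore bounded in $N$, and $(\tau\CA_N)^{-s}\to M^u(1)^{-s}$ in $L^1$. This proves $\CC_N\to\CC$.

By \eqref{zeromode}, the conformal metric under $\PP_N$ has the law of $\mathfrak a\,\CA_N/\tau\CA_N$, with $\mathfrak a$ an independent Gamma variable and with the law of $\xi$ reweighted by $(\tau\CA_N)^{-s}$. The weights converge in $L^1$, while the area measure and the eigenvalues converge in probability by Theorems~\ref{area} and~\ref{spec}. This gives the joint convergence in law.
\end{proof}

The limit $\CC$ is covariant under M\"obius transformations, with conformal weights $\frac{\alpha_i}2(Q-\frac{\alpha_i}2)$, by \cite{DKRV}. The $SO_3$ symmetry of the matrix model is thus enhanced to $PSL_2(\C)$ in the limit. For three insertions, Kupiainen, Rhodes and Vargas \cite{KRV} proved that the constant left undetermined by this covariance is given by the DOZZ formula. Up to the normalisations above and a factor depending only on $\gamma$, the DOZZ structure constants within the Seiberg bounds are therefore large $N$ limits of integrals over a single hermitian matrix.

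\section{Concluding remarks}\label{secrem}

We have shown that an integral over noncommutative geometries reproduces continuum quantum gravity on the sphere, at the level of areas, spectra and correlation functions. The proof also shows where the effective cutoff lies. The two estimates in the proof of Lemma~\ref{compare}, together with $Z_N/Z'\to1$, give $Z_N=N^{\gamma^2/4+o(1)}$. A commutative field with the same $N^2$ modes would need $N^{\gamma^2/2}$. So gravity on the fuzzy sphere is cut off at the noncommutativity length $N^{-1/2}$, rather than at the shortest wavelength $N^{-1}$.

Two choices were made at the outset. Our conformal factors are not central, so they do not define quantum metrics in the sense of \cite{BegMa,LTM}. Some such relaxation is needed, since the central metrics form a six-dimensional family for every $N$. We also took the Liouville action as given. It would be interesting to derive it from a fuzzy curvature, matter determinants and a background-independent measure on positive matrices, such as the one in \cite{FKZ}.

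Several further questions remain open. At $\gamma=2$ the exponent $\theta$ is lost and a different normalisation should be needed. We have not studied distances, and one can ask whether a natural distance between states converges to the Liouville metric. Finally, the suppression of the anomaly relied on the exponential interaction being dominated by rare large eigenvalues. This does not apply to polynomial interactions, but it suggests that sinh-Gordon and Toda theories on fuzzy surfaces may also have commutative limits without further counterterms.

\end{document}
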